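\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newcommand{\bGa}{\boldsymbol{\Gamma}}
\newcommand{\bC}{\boldsymbol{C}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\bJ}{\boldsymbol{J}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\boldf}{\boldsymbol{f}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}

\title{Lower Bounds for Monotonicity Testing\\ with Partially Ordered Ranges}
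\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of testing whether a function $f\colon\zo^n\to\zo^M$ is monotone in the coordinatewise order. When the range is totally ordered, $O(n/\eps)$ queries suffice, however large the range is. We show that no such bound holds for partially ordered ranges. For constant $\eps$ and $M\ge n^{128}$, we determine two query complexities up to a polynomial, with lower bounds that hold for adaptive testers with two-sided error:
\begin{itemize}
\item Testing monotonicity takes $\min\{M,2^{\sqrt n\log n}\}^{\Theta(1)}$ queries. In particular, the worst-case complexity over finite lattice ranges is $2^{\Theta(\sqrt n\log n)}$.
\item Testing whether $f\colon\zo^n\to(\R^M,\ell_\infty)$ is Lipschitz takes $\min\{M,2^n\}^{\Theta(1)}$ queries.
\end{itemize}
Our constructions also determine, up to a constant in the exponent, the cost of routing along shortest paths in the hypercube. Some permutation forces congestion $2^{\Omega(n)}$, and some sets of source--sink pairs in the directed hypercube allow only a $2^{-\Omega(n)}$ fraction to be joined by edge-disjoint paths. The previous bounds were roughly $\sqrt n$ and $1/\sqrt n$.
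\end{abstract}

\section{Introduction}

Monotonicity is one of the central examples in property testing. A function $f$ from $\zo^n$ to a partially ordered set $P$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\le y$. It is enough to check this on the edges of the hypercube, which suggests the \emph{edge tester}: sample random edges, and reject if one of them is violated. Goldreich et al.~\cite{GGLRS00} showed that for Boolean functions, $O(n/\eps)$ edges suffice to catch any function that is $\eps$-far from monotone. Dodis et al.~\cite{DGLRRS99} extended this to totally ordered ranges, losing a factor logarithmic in the size of the range. Chakrabarty and Seshadhri~\cite{CS13} removed that loss.

These analyses rely on the order being total. They do not cover the most familiar partially ordered range, the lattice $\zo^M$, which corresponds to functions with $M$ output bits. Treating the bits one at a time costs $O(Mn/\eps)$ queries. But a query returns all $M$ bits at once, and one might hope that the range is again irrelevant:
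\begin{quote}
Can monotonicity over $\zo^n$ be tested with $\mathrm{poly}(n/\eps)$ queries for every finite lattice range?
\end{quote}

This question is tied to an old question about routing. Consider a set of pairs $x<y$ in $\zo^n$, with all endpoints distinct. Let $\mu(n)$ be the largest number such that, in every such set, a $\mu(n)$ fraction of the pairs can be joined by edge-disjoint increasing paths. A lattice-valued function that is $\eps$-far from monotone has $\Omega(\eps2^n)$ disjoint violated pairs, and every increasing path joining such a pair contains a violated edge. So the edge tester needs only $O(n/(\eps\mu(n)))$ queries. Lehman and Ron~\cite{LR01} asked whether prescribed pairs can always be routed disjointly. Bri\"et, Chakraborty, Garc\'ia-Soriano and Matsliah~\cite{BCGM12} showed that they cannot: $\mu(n)\le n^{-1/2+o(1)}$. Their result leaves room for a polynomial tester:
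\begin{quote}
Is $\mu(n)\ge 1/\mathrm{poly}(n)$?
\end{quote}
To our knowledge both questions were open, and all known lower bounds for either problem were polynomial in $n$. We show that both answers are negative, and in each case we find the order of the exponent.

\subsection{Our Results and Discussion}

Throughout, $n$ is sufficiently large. Testers may be adaptive and may make two-sided errors. Our main result is the following.

\begin{theorem}[Monotonicity lower bound]\label{thm:mono}
There is an absolute constant $c>0$ such that for every $M\ge n^{128}$, any $\frac1{800}$-tester for monotonicity of functions $\zo^n\to\zo^M$ makes at least $\min\{M,2^{\sqrt n\log n}\}^{c}$ queries.
\end{theorem}

This is optimal up to the value of $c$. For constant $\eps$ the edge tester succeeds with $O(Mn)$ queries, and it also succeeds with $2^{O(\sqrt n\log n)}$ queries for every range that has a least and a greatest element (Proposition~\ref{prop:upper}).

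A function $f\colon\zo^n\to\R^M$ is \emph{Lipschitz} if $\|f(x)-f(y)\|_\infty$ is at most the Hamming distance between $x$ and $y$, for all $x,y$. Jha and Raskhodnikova~\cite{JR13} introduced the problem of testing this property, and for $M=1$ it takes $O(n/\eps)$ queries~\cite{CS13}. For large $M$ we show that no tester improves more than polynomially on reading the whole function.

\begin{theorem}[Lipschitz lower bound]\label{thm:lip}
There is an absolute constant $c>0$ such that for every $M\ge n^{128}$, any $\frac1{800}$-tester for the Lipschitz property of functions $\zo^n\to(\R^M,\ell_\infty)$ makes at least $\min\{M,2^{n}\}^{c}$ queries.
\end{theorem}

Our last result concerns routing. The \emph{congestion} of a family of paths is the largest number of them that use a single edge.

\begin{theorem}[Routing lower bounds]\label{thm:routing}\leavevmode
\begin{enumerate}
\item There is a permutation $\sigma$ of $\zo^n$ such that every way of joining each $x$ to $\sigma(x)$ by a shortest path has congestion $2^{\Omega(n)}$. This remains true if paths may be longer than shortest paths by a factor of $1+\frac1{640}$.
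\item $\mu(n)\le 2^{-\Omega(n)}$.
\item There is a set of $\Omega(2^n)$ pairs $x<y$, with all endpoints distinct, of which at most a $2^{-\Omega(\sqrt n\log n)}$ fraction can be joined by edge-disjoint increasing paths.
\end{enumerate}
\end{theorem}

The exponents in the first two parts are trivially of the right order. So is the exponent in the third part, as we show in Section~\ref{sec:upper}. The best previous bound for the first part that we know of is $n^{1/2-o(1)}$~\cite{BCGM12}.

Our constants are very small, and we have not tried to improve them. In particular, Theorem~\ref{thm:mono} does not identify the right polynomial when $M$ is a small power of $n$. We also leave open the Lipschitz problem for the $\ell_1$ and $\ell_2$ norms.

\subsection{Techniques}

\subsubsection{Flaps, Coins and Curbs}

Our use of coins follows the lower bound for tolerant convexity testing of Chen, De, Nadimpalli, Servedio and Waingarten~\cite{CDNSW24}. Their construction is built on Nazarov's random polytope~\cite{Naz03} and has three ingredients.
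\begin{enumerate}
\item There are exponentially many random regions, called \emph{flaps}. They are tuned so that a constant fraction of space lies in exactly one flap.
\item Each flap carries a gadget with its own random coin. The yes- and no-distributions look the same unless a tester sees two different parts of the same gadget.
\item Two queries are unlikely to do this, for one of two reasons. Distant queries are unlikely to share a flap. Nearby queries are unlikely to fall in different parts, because the parts are separated by a buffer called the \emph{curb}.
\end{enumerate}
The first and third ingredients also have analogues here, although we use no convex geometry. Our flaps are pairs $x<y$ at distance $m\le\sqrt n$, and the two parts of a gadget are the balls of radius $m/2$ around $x$ and around $y$.

The argument of~\cite{CDNSW24} is limited to tolerant, non-adaptive testers. Its curb has constant measure, and an adaptive tester can explore a flap once it has found one. Our argument has neither limitation.

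\subsubsection{An Exponentially Thin Curb}

A set that separates $x$ from $y$ must meet every increasing path between them, so it is much larger than the pair itself. The curb can therefore be small only if exponentially many pairs share it. The difficulty is that a path may flip the $m$ coordinates in any order.

We handle all orders with an expander. Divide the coordinates into $m$ blocks, one for each edge of a constant-degree expander, and let each pair differ in one coordinate per block. Each vertex of the expander sees the blocks on its edges, and we mark a random $n^{-\Omega(1)}$ fraction of its possible views. We keep a pair only if, at every vertex, the views that are partway between $x$ and $y$ are marked. Halfway along any path, expansion forces a constant fraction of the vertices to be partway through their edges. The midpoint thus has $\Omega(m)$ marked views, which a fixed point has with probability only $n^{-\Omega(m)}$. Nothing is required of the views at $x$ and $y$ themselves, so the pairs can still cover a constant fraction of the cube.

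\subsubsection{Handling Adaptivity}

With many output coordinates available, gadgets can overlap without interfering. We give each pair a random \emph{name}, which selects the output coordinates that its gadget uses. A tester that explores around $x$ learns the name of $x$, but that says nothing about where $y$ is. Until it has seen both ends of one pair, it receives only random names, and adaptivity is of no use.

\subsection{Related Work}

For Boolean functions, the query complexity of monotonicity testing is $n^{1/2\pm o(1)}$~\cite{KMS18,CCCPS25}. For large totally ordered ranges it is $\Theta(n)$~\cite{BBM12,CS13}. Hardness caused by a general \emph{domain} was studied in~\cite{FLNRRS02} and recently in~\cite{Yos26}. Milionis and Pires~\cite{MP26} study a different monotonicity notion for vector-valued maps, which arises in mechanism design. Submodularity is another local property of the hypercube whose testing complexity is now known to be $2^{\tilde\Theta(\sqrt n)}$~\cite{SV14,PY26}. Our subexponential upper bound adapts the repair argument of~\cite{SV14}.

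The scheme of~\cite{CDNSW24} itself draws on work on Boolean monotonicity. Belovs and Blais~\cite{BB16} brought Talagrand's random formulas~\cite{Tal96} into testing lower bounds, and gadgets with independent coins appear in~\cite{PRW22,CDLNS24}. Using expansion to force every ordering through a bottleneck is familiar from proof complexity~\cite{Urq87}. Our comparison of transcripts is an instance of the H-coefficient method~\cite{Pat08}.

Szymanski~\cite{Szy89} conjectured that every permutation of the hypercube can be routed with no two paths using an edge in the same direction. Lubiw~\cite{Lub90} refuted the version that requires shortest paths, and~\cite{BCGM12} gave the polynomial bound mentioned above. Without a length restriction, constant congestion is always possible by simulating a Bene\v s network. Our results do not bear on that version of the conjecture.

\section{Preliminaries}

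Random variables are written in boldface, and logarithms are to base two.

\subsection{The Hypercube}

We identify points of $\zo^n$ with subsets of $[n]$. We write $|x|$ for Hamming weight and $d(x,y)$ for Hamming distance. We use the standard bound $\sum_{i\le r}\binom ni\le(en/r)^r$ for real $1\le r\le n$.

Fix the constants $\gamma=1/640$ and $a=2^{-45}$, and define $A$ by $A^a=2^{19}$. Call $m$ \emph{admissible} if it is a positive multiple of $32$ and $m\le n/A$. We write
\[
h=h(m):=(n/m)^m .
\]
This function is increasing for $m\le n/e$. For admissible $m$, a Hamming ball of radius $m/2$ has at most $h$ points, and
\begin{equation}\label{eq:h}
2^{19m}\le h^a,\qquad\qquad h\ge(n/32)^{32}.
\end{equation}

Suppose that $d(x,y)=m$. We say that $z$ is \emph{midway} for $(x,y)$ if $d(x,z)\le m/2$ and $d(z,y)\le m/2+\gamma m$. On any path from $x$ to $y$ of length at most $(1+\gamma)m$, the point reached after $m/2$ steps is midway.

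\begin{fact}\label{fact:mid}
If $z$ is midway for $(x,y)$, then there is $D'\subseteq x\oplus y$ with $m/3\le|D'|\le m/2$ and $d(z,x\oplus D')\le\gamma m/2$.
\end{fact}
\begin{proof}
Write $x\oplus z=D'\cup F$, with $D'\subseteq x\oplus y$ and $F$ disjoint from $x\oplus y$. Then $|D'|+|F|\le m/2$ and $m-|D'|+|F|\le m/2+\gamma m$. Adding the two gives $|F|\le\gamma m/2$, and the second gives $|D'|\ge m/2-\gamma m$.
\end{proof}

\subsection{Expanders}

Marcus, Spielman and Srivastava~\cite{MSS18} proved that bipartite Ramanujan multigraphs exist for every degree and every even number of vertices. So for every even $k$ there is a $32$-regular bipartite multigraph $G_k=(V,E)$ on $k$ vertices whose second largest eigenvalue is at most $2\sqrt{31}<12$. By the standard spectral bound on cuts, every $U\subseteq V$ satisfies
\begin{equation}\label{eq:exp}
e(U,V\setminus U)\ge 20\,|U|\,(k-|U|)/k .
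\end{equation}
Let $E(v)$ be the set of edges at $v$. A set $I\subseteq E$ \emph{splits} $v$ if $2\le|I\cap E(v)|\le30$.

\begin{lemma}\label{lem:split}
If $|E|/3\le|I|\le2|E|/3$, then $I$ splits at least $k/20$ vertices.
\end{lemma}
\begin{proof}
Let $U$ be the set of vertices with at least $31$ edges in $I$, let $L$ be the set with at most one, and let $S$ be the set of split vertices. Suppose that $|S|<k/20$. Since $|E|=16k$,
\[
32k/3\le2|I|\le32|U|+32|S|+k,
\]
so $|U|\ge k/4$. The same argument for $E\setminus I$ gives $|L|\ge k/4$. By~\eqref{eq:exp}, at least $3.75k$ edges leave $U$.

An edge between $U$ and $L$ is either the only edge of $I$ at its end in $L$, or the only edge outside $I$ at its end in $U$. So there are at most $k$ such edges. Fewer than $1.6k$ edges touch $S$. This is a contradiction.
\end{proof}

\subsection{Property Testing}

A function is \emph{$\eps$-far} from a property if it differs from every function with the property on at least $\eps2^n$ points. An \emph{$\eps$-tester} accepts functions with the property, and rejects $\eps$-far functions, each with probability at least $2/3$. A pair $x,y$ is \emph{violated} if the values $f(x),f(y)$ contradict the defining inequality of the property. We use Yao's principle in the following form.

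\begin{lemma}\label{lem:yao}
Let $\Dyes$ be supported on functions with the property, and let a draw from $\Dno$ be $\eps$-far with probability at least $1/400$. Suppose that for every deterministic $q$-query algorithm, the transcripts under $\Dyes$ and $\Dno$ are at total variation distance $o(1)$. Then every $\eps$-tester makes $\Omega(q)$ queries.
\end{lemma}
\begin{proof}
A constant number of repetitions reduces the error of a tester to $10^{-4}$. Its acceptance probabilities under $\Dyes$ and $\Dno$ then differ by at least $1/500$. The same is true for some fixed choice of its random bits.
\end{proof}

\section{Curbed Matchings}

All three theorems follow from the existence of the following object. A \emph{matching} is a set of ordered pairs $(x,y)$ of points, no two of which have the same \emph{source} $x$ or the same \emph{sink} $y$. A point may be the source of one pair and the sink of another.

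\begin{definition}\label{def:curbed}
Let $m$ be admissible. An \emph{$m$-curbed matching} is a random matching $\bPi$ of pairs at distance $m$, together with a random set $\bC\subseteq\zo^n$, such that:
\begin{enumerate}
\item[(M1)] $\E|\bPi|\ge2^n/120$;
\item[(M2)] $\Pr[(x,y)\in\bPi]\le4^m/h$ for all $x,y$;
\item[(M3)] every point that is midway for a pair of $\bPi$ lies in $\bC$;
\item[(M4)] $\Pr[z\in\bC]\le h^{-a}$ for all $z$.
\end{enumerate}
It is \emph{directed} if $x<y$ for all $(x,y)\in\bPi$.
\end{definition}

\subsection{A Useful Estimate}

Two fixed queries are unlikely to see both ends of any pair. As in~\cite{CDNSW24}, the proof depends on whether the queries are near each other or far apart.

\begin{lemma}\label{lem:two}
For any $m$-curbed matching and any $z,z'\in\zo^n$,
\[
\Pr\big[\text{some }(x,y)\in\bPi\text{ has }d(x,z)\le m/2\text{ and }d(y,z')\le m/2\big]\le h^{-a}.
\]
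\end{lemma}
\begin{proof}
\textbf{Case 1: $d(z,z')\le\gamma m$.} If the event occurs, then $z$ is midway for $(x,y)$. The bound follows from (M3) and (M4).

\medskip\noindent\textbf{Case 2: $d(z,z')>\gamma m$.} We count the pairs $(x,y)$ at distance $m$ that satisfy the two inequalities. Put
\[
\Delta=z\oplus z',\quad S=x\oplus z,\quad S'=y\oplus z',\quad D=x\oplus y,\quad R=(S\cup S')\setminus\Delta .
\]
We have $S\oplus S'\oplus D=\Delta$ and $|S|+|S'|+|D|\le2m$. Each coordinate of $\Delta$ lies in at least one of $S,S',D$, and each coordinate of $R$ lies in exactly two. Hence $|\Delta|+2|R|\le2m$.

It follows that $|R|\le(1-\gamma/2)m$, so there are at most $3^mh^{1-\gamma/2}$ choices for $R$. Both $S$ and $S'$ are subsets of $\Delta\cup R$, which has at most $2m$ elements. So given $R$, there are at most $16^m$ choices for $(x,y)$. By (M2) and~\eqref{eq:h}, the probability is at most $192^mh^{-\gamma/2}\le h^{a-\gamma/2}\le h^{-a}$.
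\end{proof}

\subsection{A Directed Construction}

\begin{proposition}\label{prop:directed}
For every admissible $m\le\sqrt n$ there is a directed $m$-curbed matching.
\end{proposition}

Let $k=m/16$, so that $G_k=(V,E)$ has $m$ edges. Let $b=\lfloor n/m\rfloor$. Then $b\ge m$, $b\ge n/(2m)$ and $b\ge\sqrt n-1$. Fix disjoint \emph{blocks} $B_e\subseteq[n]$ of size $b$, one for each $e\in E$. The \emph{view} $z|_v$ of a point $z$ at a vertex $v$ is the restriction of $z$ to the blocks of $E(v)$.

Let $\kappa=2^{32}-66$, which is the number of subsets of $E(v)$ that split $v$. Set
\[
\Lambda=b^{1/4},\qquad p=\Lambda^{-1/\kappa},\qquad \theta=\tfrac1{60}(2/b)^m .
\]
A \emph{candidate} is a pair $(x,x\cup D)$, where $D$ consists of one coordinate from each block and is disjoint from $x$. There are $2^n(b/2)^m$ candidates. For $I\subseteq E$, let $D_I$ be the part of $D$ in the blocks of $I$. We draw $\bPi$ and $\bC$ as follows.

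\begin{enumerate}
\item For each vertex $v$, \emph{mark} each of its $2^{32b}$ possible views independently with probability $p$. Let $\bC$ be the set of points whose view is marked at $k/40$ or more vertices.
\item Call a candidate \emph{guarded} if $(x\cup D_I)|_v$ is marked for every $v$ and every $I\subseteq E(v)$ that splits $v$. This asks for $\kappa$ distinct marks at each vertex, so it has probability $\Lambda^{-k}$.
\item Form $\bGa$ by keeping each guarded candidate independently with probability $\theta\Lambda^k$, which is at most $1$. Each candidate then lies in $\bGa$ with probability exactly $\theta$.
\item Let $\bPi$ consist of the members of $\bGa$ that share neither their source nor their sink with another member.
\end{enumerate}

The last step corresponds to keeping the uniquely violated points of Nazarov's body. We show that it discards at most half of $\bGa$ on average. For $J\subseteq E$, let $W(J)$ be the number of vertices with at least two edges in $J$.

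\begin{lemma}\label{lem:sum}
$\sum_{J\subseteq E}(2/b)^{|J|}\Lambda^{W(J)}\le15$.
\end{lemma}
\begin{proof}
Let $\bJ$ contain each edge independently with probability $2/(b+2)$. The sum equals
\[
(1+2/b)^m\,\E\big[\Lambda^{W(\bJ)}\big]\le e^2\,\E\big[\Lambda^{W(\bJ)}\big].
\]
Write $W=W_1+W_2$ according to the two sides of $G_k$. Vertices on the same side have disjoint edge sets. So for $i=1,2$,
\[
\E\big[\Lambda^{2W_i(\bJ)}\big]\le\Big(1+\tbinom{32}{2}(2/b)^2\Lambda^2\Big)^{k/2}\le\exp\big(992\,k\,b^{-3/2}\big)\le2,
\]
since $k\le b$ and $b$ is large. By Cauchy--Schwarz, $\E[\Lambda^{W(\bJ)}]\le2$. Finally, $2e^2<15$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:directed}]
Clearly $\bPi$ is a directed matching of pairs at distance $m$.

\emph{(M1).} We have $\E|\bGa|=2^n/60$. Consider distinct candidates $(x,x\cup D)$ and $(x,x\cup\tilde D)$ with the same source. Let $J$ be the set of blocks on which $D$ and $\tilde D$ agree. For $I,I'\subseteq E(v)$, the views $(x\cup D_I)|_v$ and $(x\cup\tilde D_{I'})|_v$ coincide only if $I=I'\subseteq J$. Splitting sets have at least two elements, so the two candidates require a common mark at no more than $W(J)$ vertices. Each such vertex raises the probability that both are guarded by a factor of at most $p^{-\kappa}=\Lambda$. Hence both lie in $\bGa$ with probability at most $\theta^2\Lambda^{W(J)}$.

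Given $J$, there are at most $b^{2m-|J|}$ choices for $(D,\tilde D)$, and then $2^{n-2m+|J|}$ choices for $x$. By Lemma~\ref{lem:sum}, the expected number of ordered pairs of distinct members of $\bGa$ with the same source is at most
\[
\sum_J2^n(b/2)^{2m-|J|}\,\theta^2\Lambda^{W(J)}=\frac{2^n}{3600}\sum_J(2/b)^{|J|}\Lambda^{W(J)}\le\frac{2^n}{240}.
\]
The same bound holds for sinks. Indeed, with $y=x\cup D$, the required views at $v$ are $(y\setminus D_{E(v)\setminus I})|_v$, and $E(v)\setminus I$ splits $v$ exactly when $I$ does. Thus $\E|\bPi|\ge2^n/60-2\cdot2^n/240=2^n/120$.

\emph{(M2).} The probability is at most $\theta\le(4m/n)^m=4^m/h$.

\emph{(M3).} Let $z$ be midway for $(x,x\cup D)\in\bPi$. By Fact~\ref{fact:mid}, $z$ is within distance $\gamma m/2$ of a point $w=x\cup D_I$ with $m/3\le|I|\le m/2$. By Lemma~\ref{lem:split}, the set $I$ splits at least $k/20$ vertices. The view of $w$ is marked at each of them, because the pair is guarded. Each coordinate is seen by at most two vertices, so the views of $z$ and $w$ differ at no more than $\gamma m=k/40$ vertices. Hence $z\in\bC$.

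\emph{(M4).} The $k$ views of a fixed point are marked independently. Since $1/(2560\kappa)\ge2a$,
\[
\Pr[z\in\bC]\le2^kp^{k/40}=2^k\,b^{-m/(2560\kappa)}\le4^mh^{-2a}\le h^{-a}.\qedhere
\]
\end{proof}

\subsection{An Undirected Construction}

If the pairs need not be comparable, then $m$ can be linear in $n$ and the matching can be written down explicitly.

\begin{proposition}\label{prop:undirected}
For every admissible $m$ there is an $m$-curbed matching with the following additional properties. In every outcome, $\bPi=\{(x,\sigma(x)):x\in\zo^n\}$ for an involution $\sigma$, and $|\bC|\le h^{-a}2^n$. Each pair at distance $m$ lies in $\bPi$ with probability exactly $1/\binom nm$.
\end{proposition}
\begin{proof}
Use $G_m=(V,E)$, which has $m$ vertices and $16m$ edges. Let $r=\lfloor\frac1{32}\log(n/m)\rfloor$. This time the blocks belong to the vertices. Give each $v\in V$ its own $2^{32r}\le n/m$ coordinates, indexed as $(v,i)$ with $i\in(\F_2^r)^{E(v)}$. For a point $z$, a vertex $v$ and an edge $e$ with ends $u,v$, define
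\[
s_v(z)=\sum_i z_{(v,i)}\,i\in(\F_2^r)^{E(v)},\qquad\qquad \delta_e(z)=s_u(z)_e+s_v(z)_e\in\F_2^r .
\]
For a uniformly random point, the vectors $s_v$ are independent and uniform. Hence so are the values $\delta_e$.

For a point $x$, let $i_v(x)=(\delta_e(x))_{e\in E(v)}$. For $U\subseteq V$, let $x^U$ be obtained from $x$ by flipping the coordinate $(v,i_v(x))$ for each $v\in U$. These flips add $\delta_e(x)$ to $\delta_e$ once for each end of $e$ in $U$. Therefore
\[
\delta_e(x^U)=\begin{cases}0&\text{if exactly one end of $e$ is in $U$,}\\ \delta_e(x)&\text{otherwise.}\end{cases}
\]
In particular, $\sigma_0(x):=x^V$ preserves every $\delta_e$. So $\sigma_0$ is an involution that moves every point by distance $m$.

Let $C_0$ be the set of $z$ with $\delta_e(z)=0$ for at least $3m$ edges. Then
\[
|C_0|/2^n\le2^{16m-3rm}\le2^{19m}h^{-3/32}\le h^{-a}.
\]
Let $z$ be midway for $(x,\sigma_0(x))$. By Fact~\ref{fact:mid}, it is within distance $\gamma m/2$ of some $x^U$ with $m/3\le|U|\le m/2$. By~\eqref{eq:exp}, at least $4m$ edges leave $U$, and $\delta_e(x^U)=0$ for all of them. Each coordinate affects at most $32$ of the values $\delta_e$, so at most $16\gamma m\le m$ of these values differ at $z$. Hence $z\in C_0$.

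Now let $\bPi$ and $\bC$ be the images of $\{(x,\sigma_0(x)):x\in\zo^n\}$ and $C_0$ under a uniformly random automorphism of the hypercube. Then (M1) and (M3) hold. Automorphisms act transitively on points, which gives (M4). They also act transitively on the $2^n\binom nm$ ordered pairs at distance $m$. So each such pair lies in $\bPi$ with probability $1/\binom nm\le1/h$, which gives (M2).
\end{proof}

\section{A Two-Sided Adaptive Lower Bound for Monotonicity}

\subsection{The $\Dyes$ and $\Dno$ Distributions}\label{sec:colors}

\paragraph{Names, coins and colors.}
Draw an $m$-curbed matching $\bPi$, and let $N=\lceil h^3\rceil$. Place a \emph{source token} and a \emph{sink token} at every point of $\zo^n$. For each $(x,y)\in\bPi$, group the source token at $x$ with the sink token at $y$. Every other token forms a group by itself.

Give each group an independent uniform \emph{name} in $[N]$, and draw an independent uniform bit $\bc_\alpha$ for each $\alpha\in[N]$. A token with name $\alpha$ receives a \emph{color} in $[N]\times\zo$:
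\begin{itemize}
\item in the \emph{yes-coloring}, a source token gets $(\alpha,\bc_\alpha)$ and a sink token gets $(\alpha,1-\bc_\alpha)$;
\item in the \emph{no-coloring}, both kinds of token get $(\alpha,\bc_\alpha)$.
\end{itemize}
For a color $\chi$, let $\bX_\chi$ be the set of points whose source token has color $\chi$. Define $\bY_\chi$ in the same way for sink tokens. In the yes-coloring, at least one of $\bX_\chi,\bY_\chi$ is empty for every $\chi$. In the no-coloring, every pair of $\bPi$ lies in $\bX_\chi\times\bY_\chi$ for some $\chi$.

\paragraph{The functions.}
In this section $\bPi$ is the directed matching of Proposition~\ref{prop:directed}. The function $\boldf$ has one output bit for each level $\ell\in\{0,\dots,n\}$ and each color $\chi$:
\[
\boldf_{\ell,\chi}(z)=\begin{cases}
\mathbf 1\big[\text{some }x\in\bX_\chi\text{ has }|x|=\ell\text{ and }x\le z\big]&\text{if }|z|<\ell+m/2,\\[2pt]
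\mathbf 1\big[\text{no }y\in\bY_\chi\text{ has }|y|=\ell+m\text{ and }z\le y\big]&\text{if }|z|\ge\ell+m/2.
\end{cases}
\]
There are $2(n+1)N\le h^4$ output bits. For any $M\ge h^4$, we pad with zeros to obtain a function into $\zo^M$. The yes-coloring gives $\Dyes$, and the no-coloring gives $\Dno$.

\subsection{Distance to Monotonicity}

\begin{lemma}\label{lem:dist}
Every function in the support of $\Dyes$ is monotone. A draw from $\Dno$ is $\frac1{800}$-far from monotone with probability at least $\frac1{400}$.
\end{lemma}
\begin{proof}
Each of the two expressions defining $\boldf_{\ell,\chi}$ is monotone in $z$. In the yes-coloring, either the first is identically $0$ or the second is identically $1$. So every output bit is monotone.

In the no-coloring, let $(x,y)\in\bPi$, let $\chi$ be its color, and let $\ell=|x|$. Then $x<y$, while $\boldf_{\ell,\chi}(x)=1$ and $\boldf_{\ell,\chi}(y)=0$. Let $\bZ$ be the number of violated pairs in $\bPi$. By (M1) we have $\E[\bZ]\ge2^n/200$, and always $\bZ\le2^n$. So $\bZ\ge2^n/400$ with probability at least $1/400$. A monotone function must differ from $\boldf$ on an endpoint of each violated pair, and each point lies in at most two pairs.
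\end{proof}

\subsection{Indistinguishability}

The value $\boldf(z)$ is determined by the colors of the tokens within distance $m/2$ of $z$. We give the tester a stronger \emph{color oracle}, which answers a query $z$ by revealing all of these colors.

\begin{lemma}\label{lem:indist}
Take any $m$-curbed matching, directed or not. For any deterministic adaptive algorithm making $q\le h^{a/3}$ queries to the color oracle, the transcripts under the yes-coloring and the no-coloring are at total variation distance $o(1)$.
\end{lemma}
\begin{proof}
We compare both colorings with the \emph{ideal} coloring, in which all tokens receive independent uniform colors.

A possible transcript specifies $q$ queries, the set $T$ of tokens that they reveal, and a color for each token in $T$. We have $|T|\le2qh$. The algorithm is deterministic, so this transcript occurs exactly when the tokens of $T$ have the specified colors. Its ideal probability is therefore $(2N)^{-|T|}$.

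Call a transcript \emph{good} if its tokens have distinct names. Under the ideal coloring, each newly revealed token has a fresh uniform name. So the transcript fails to be good with probability at most $(2qh)^2/N$.

Now fix a good transcript. Its queries are fixed points, so we may apply Lemma~\ref{lem:two} to each of the $q^2$ ordered pairs of them. With probability at least $1-q^2h^{-a}$ over $\bPi$, no two tokens of $T$ are in the same group. Condition on any such outcome of $\bPi$. The names of the tokens in $T$ are then independent and uniform. If they take the specified distinct values, then the second entries of their colors come from distinct coins, and so are also independent and uniform. Thus, under either coloring, the transcript has probability at least
\[
(1-q^2h^{-a})\,(2N)^{-|T|}.
\]
Summing over good transcripts, each of the two transcript distributions is within total variation distance
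\[
q^2h^{-a}+(2qh)^2/N\le h^{-a/3}+4h^{2a/3-1}
\]
of the ideal one. This is $o(1)$ by~\eqref{eq:h}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mono}}\label{sec:proofmono}

Let $m$ be the largest admissible value with $m\le\sqrt n$ and $h(m)^4\le M$. It exists because $h(32)^4\le n^{128}$. By Lemmas~\ref{lem:yao}, \ref{lem:dist} and~\ref{lem:indist}, every $\frac1{800}$-tester makes $\Omega(h^{a/3})$ queries.

If $m+32\le\sqrt n$, then $M<h(m+32)^4\le h(2m)^4\le h(m)^8$, so $h>M^{1/8}$. Otherwise $h\ge(\sqrt n)^{\sqrt n-32}=2^{\Omega(\sqrt n\log n)}$. In both cases the theorem follows.\qed

\section{A Two-Sided Adaptive Lower Bound for the Lipschitz Property}

\subsection{The $\Dyes$ and $\Dno$ Distributions}

We use the colorings of Section~\ref{sec:colors} with the matching of Proposition~\ref{prop:undirected}. Let $\rho=m/2+1$ and write $t_+=\max\{t,0\}$. The function has one coordinate for each color:
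\[
\boldf_\chi(z)=\big(\rho-d(z,\bX_\chi)\big)_+-\big(\rho-d(z,\bY_\chi)\big)_+ ,
\]
where the distance to the empty set is infinite. There are $2N\le h^4$ coordinates, and we pad with zeros as before. Again $\boldf(z)$ is determined by the color oracle's answer at $z$.

\subsection{Proof of Theorem~\ref{thm:lip}}

Each of the two terms in $\boldf_\chi$ is Lipschitz. In the yes-coloring one of them vanishes, so $\boldf$ is Lipschitz.

For the no-coloring, condition on $\bPi$ and take $(x,y)\in\bPi$. Consider the sink tokens within distance $m/2$ of $x$ and the source tokens within distance $m/2$ of $y$. There are at most $2h$ of them, and none is in the group of $(x,y)$. So with probability at least $1-2h/N$, none has the color $\chi$ of that group. In this case
\[
\boldf_\chi(x)-\boldf_\chi(y)=2\rho>m=d(x,y).
\]
The expected number of violated pairs in $\bPi$ is therefore at least $2^n/200$. As in Lemma~\ref{lem:dist}, $\boldf$ is $\frac1{800}$-far from Lipschitz with probability at least $\frac1{400}$.

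By Lemmas~\ref{lem:yao} and~\ref{lem:indist}, every $\frac1{800}$-tester makes $\Omega(h^{a/3})$ queries whenever $M\ge h^4$. Take the largest admissible $m$ with $h(m)^4\le M$. If $m+32$ is admissible, then $h>M^{1/8}$ as in Section~\ref{sec:proofmono}. Otherwise $m\ge n/A-32$, and $h\ge A^m=2^{\Omega(n)}$.\qed

\section{Lower Bounds for Routing}

\begin{proof}[Proof of Theorem~\ref{thm:routing}]
By (M3), every path of length at most $(1+\gamma)m$ that joins a pair of $\bPi$ passes through $\bC$. It therefore uses one of the at most $n|\bC|$ edges that touch $\bC$.

\emph{Part 1.} Apply Proposition~\ref{prop:undirected} with the largest admissible $m$, so that $m=\Theta(n)$. Every outcome gives a permutation and a curb with $|\bC|\le2^{n-19m}$, by~\eqref{eq:h}. There are $2^n$ paths, so some edge carries at least $2^{19m}/n$ of them.

\emph{Part 2.} Use the same distribution. There are $2^{n-m}\binom nm$ pairs $x<y$ at distance $m$, so $\bPi$ contains $2^{n-m}$ of them in expectation. Fix an outcome that contains at least this many. Their endpoints are all distinct, because $\sigma$ is an involution. At most $n2^{n-19m}$ of them can be joined by edge-disjoint increasing paths. Hence $\mu(n)\le n2^{-18m}$.

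\emph{Part 3.} Apply Proposition~\ref{prop:directed} with the largest admissible $m\le\sqrt n$, so that $h=2^{\Omega(\sqrt n\log n)}$. By (M1), we have $|\bPi|\ge2^n/240$ with probability at least $1/240$. By (M4) and Markov's inequality, $|\bC|>500h^{-a}2^n$ with probability at most $1/500$. So some outcome has $|\bPi|\ge2^n/240$ and $|\bC|\le500h^{-a}2^n$.

The pairs of a directed matching link up into vertex-disjoint chains. Taking alternate pairs along each chain leaves at least $2^n/480$ pairs with distinct endpoints. At most $500nh^{-a}2^n$ of these can be joined by edge-disjoint increasing paths.
\end{proof}

\section{Matching Upper Bounds}\label{sec:upper}

The following simple bounds show that our results are tight up to the constants in the exponents. Fix $0<\eps<1$ and let $t=\lceil\sqrt{n\ln(4/\eps)}\rceil$. Call a point \emph{central} if its weight is within $t$ of $n/2$. By Hoeffding's inequality, at most $\eps2^n/2$ points are not central.

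\begin{proposition}\label{prop:upper}
The edge tester is an $\eps$-tester with
\begin{enumerate}
\item $O(Mn/\eps)$ queries, for monotonicity with range $\zo^M$ and for the Lipschitz property with range $(\R^M,\ell_\infty)$;
\item $O((n+1)^{t+1}/\eps)$ queries, for monotonicity with any range that has a least and a greatest element.
\end{enumerate}
\end{proposition}
\begin{proof}
Both properties in the first part hold exactly when they hold for each output coordinate. So if $f$ is $\eps$-far, then some coordinate is $(\eps/M)$-far. A Boolean function that is $\eps'$-far from monotone violates an $\Omega(\eps'/n)$ fraction of the edges~\cite{GGLRS00}. The same is true of a real-valued function that is $\eps'$-far from Lipschitz~\cite{CS13}. This proves the first part.

For the second part we follow~\cite{SV14}. Let $B$ be the set of endpoints of violated edges. Let $B^-$ be the downward closure of $\{x\in B:|x|\le n/2\}$, and let $B^+$ be the upward closure of the rest of $B$. These two sets are disjoint. Change $f$ to the least element on $B^-$ and to the greatest element on $B^+$.

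Consider an edge $x<y$. If $x\in B^-$ or $y\in B^+$, it is now satisfied. Otherwise neither endpoint lies in $B^-\cup B^+$, so the edge was satisfied before and is unchanged. Hence the new function is monotone.

Every central point of $B^-\cup B^+$ is within distance $t$ of $B$. So if $f$ is $\eps$-far from monotone, then $|B|(n+1)^t\ge\eps2^n/2$. At least $|B|/2$ edges are violated, and the bound follows.
\end{proof}

Finally, consider any set of at least $\eps2^n$ pairs $x<y$ with distinct endpoints, for a constant $\eps$. At least half of the pairs have two central endpoints. Join each of these by any increasing path, which has length at most $2t$. If two of the paths meet, their sources are within distance $4t$. A greedy choice therefore yields vertex-disjoint paths for an $\Omega((n+1)^{-4t})=2^{-O(\sqrt n\log n)}$ fraction of the pairs. This matches the third part of Theorem~\ref{thm:routing}.

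\end{document}
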